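# The sharp constant in the counting and sampling Lovász local lemma

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a constraint satisfaction problem in which each constraint is violated with probability at most $p$ and shares variables with fewer than $D$ others. Approximate counting and sampling were known to be tractable for $pD^2\le 1/(4e)$ and intractable beyond $pD^2=4e^2+o(1)$. We close this gap for large $D$ and arbitrary constraints of width at most $D^{1/100}$: both problems are tractable whenever $pD^2\le 4e^2-\eta$. We also count and sample solutions of $k$-CNF formulas up to variable degree $(e-\eta)2^{k/2}$. This gains a factor of order $k$ and is asymptotically optimal for even $k$.

## 1. Introduction

A constraint satisfaction problem (CSP) has $n$ independent variables $X_v$, each uniform on a domain of size at most $q$, and a set $\mathcal C$ of $m$ constraints. A constraint $c$ has a nonempty scope $S_c$ of at most $k$ variables and a violation indicator $B_c$ with $\mathbb EB_c\le p$. Each scope meets the scopes of at most $\Delta$ other constraints.

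### Previous results

Building on Moitra [12], Jain, Pham and Vuong [9] gave deterministic approximate counting and approximate sampling in time $(n/\varepsilon)^{\mathrm{poly}(k,\Delta,\log q)}$ when $q^3kp\Delta^7$ is below a small constant. He, Wang and Yin [6] lowered the exponent to $5$. Wang and Yin [15] reached $2+o_q(1)$ for atomic constraints.

The best known condition is
$$p(\Delta+1)^2\le \frac1{4e},$$
due to Liu, Wang, Yin, Zhang and Zhou [10]. Achlioptas [1] and Jain, Mizgerd and Pham [8] gave samplers and asymmetric versions at the same scale. For $k$-CNF formulas in which each variable lies in at most $d$ clauses, this condition covers $d$ up to about $2^{k/2}/(2\sqrt e\,k)$. For monotone formulas, Hermon, Sly and Zhang [7] reached $d\le c2^{k/2}$ for some constant $c>0$.

### New results

**Theorem 1.** For every $\eta>0$ there is $D_0$ with the following property. Suppose that an integer $D\ge D_0$ satisfies
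$$\Delta+1\le D,\qquad k\le D^{1/100},\qquad pD^2\le 4e^2-\eta .$$
Then the number of solutions can be approximated deterministically within a factor $1\pm\varepsilon$, and a uniform solution can be sampled within total variation distance $\varepsilon$. Both algorithms run in time $(nD/\varepsilon)^{O(kD^2\log(qD))}$.

**Theorem 2.** Fix $\eta>0$ and $q\ge2$, and let $k$ be sufficiently large. The same conclusions hold, with $D=\lceil 3kq^{k/2}\rceil$, for $k$-CNF formulas ($q=2$, exactly $k$ variables per clause) and for proper $q$-colourings of $k$-uniform hypergraphs, provided that every variable lies in at most
$$d\le(e-\eta)\,q^{k/2}$$
constraints.

Theorem 1 improves the constant of [10] by a factor approaching $16e^3\approx321$.

**Optimality.** Unless $\mathrm{NP}=\mathrm{RP}$, the hard-core partition function on graphs of maximum degree $d\ge3$ has no FPRAS at activities above $(d-1)^{d-1}/(d-2)^d\sim e/d$ [5, 14]. Give each vertex a variable in $[Q]$ and forbid $X_u=X_v=1$ on each edge. This encodes activity $1/(Q-1)$, with $p=Q^{-2}$ and $\Delta+1\le 2d-1$. Hence counting is hard at $pD^2=4e^2+o(1)$, already for $k=2$. Writing a variable with $Q=2^{k/2}$ as $k/2$ bits gives hardness for $k$-CNF at $d=(e+o(1))2^{k/2}$ for even $k$. This reduction is from [3], and the constant $4e^2$ is recorded in [10].

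**Limitations.** The results are asymptotic, and Theorem 1 restricts the width. The algorithms of [8, 10] have neither restriction and are faster in their smaller range.

### Method

As in [10, 15], we add constraints one at a time. As in [9, 12], we estimate a marginal by a linear program. We show that any two feasible points of our program give almost the same marginal.

The proof uses a recursion in the style of Weitz [16]. Its main term is damped by $\sigma e^{-\sigma}\le 1/e$, as in the square-root potential method for hard-core models [11, 13]. Without damping, the main term grows in $L^2$ at rate $D\sqrt p/2$. Comparing the two rates gives $4e^2$.

The main difficulty is that conditioning destroys the local lemma condition. We restore it by revealing further variables, in a process reminiscent of Beck's [2], and pay for this with a fractional power of the partition function.

## 2. A growth condition

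Put
$$\Lambda=\log^3D,\qquad \bar p=\Lambda/D^2,\qquad L=\lceil(\log\log D)^2\rceil .$$
Note that $\Lambda^{O(L)}=D^{o(1)}$.

For $\mathcal F\subseteq\mathcal C$ and a set $W$ of variables, let $\mathcal F(W)$ be the set of constraints of $\mathcal F$ whose scopes meet $W$. For $W$ contained in a scope, define functions of $X_W$ by
$$G_0(\mathcal F,W)=\min\Big\{1,\sum_{c\in\mathcal F(W)}\mathbb E[B_c\mid X_W]\Big\},$$
$$G_{\ell+1}(\mathcal F,W)=\sum_{c\in\mathcal F(W)}\mathbb E\big[B_c\,G_\ell(\mathcal F\setminus\mathcal F(W),S_c\setminus W)\mid X_W\big].$$
By induction, $G_\ell$ is increasing in $\mathcal F$. It is unchanged if we remove from $W$ variables that lie in no constraint of $\mathcal F$. We call these two facts *monotonicity*.

**Hypothesis (H).** The number $\alpha\in[1,e)$ is fixed and $D$ is sufficiently large in terms of $\alpha$. We have $\Delta+1\le D$, $k\le D^{1/100}$ and $p\le\bar p$. For all $\mathcal F$ and $W$ as above,
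$$\|G_L(\mathcal F,W)\|_2\le 2\Lambda\,\alpha^LD^{-1/2}. \tag{1}$$

This hypothesis is preserved when constraints are deleted.

**Lemma 3.** The instances of Theorems 1 and 2 satisfy (H), with $\alpha$ depending only on $\eta$.

*Proof.* The conditions other than (1) are immediate. For Theorem 2, use $\Delta+1\le kd$, $p\le q^{1-k}$ and $q^{1-k}D^2\le16k^2q\le\Lambda$.

Write $G^c=G_\ell(\mathcal F\setminus\mathcal F(W),S_c\setminus W)$ and $f_c=\mathbb E[B_cG^c\mid X_W]$, so that $G_{\ell+1}=\sum_cf_c$. Since $G^c$ is independent of $X_W$, induction gives
$$\|G_\ell\|_\infty\le\Lambda^\ell,\qquad \mathbb EG_\ell\le\Lambda^{\ell+1}/D .$$

*Theorem 1.* Take $\alpha\in[1,e)$ with $4\alpha^2\ge 4e^2-\eta$. Let $u_\ell$ be the least number such that $\|G_\ell(\mathcal F,W)\|_2\le u_\ell|\mathcal F(W)|^{1/2}$ always holds. Then $u_0\le\sqrt{\bar p}$.

Suppose that $S_c$ meets $i_c$ constraints of $\mathcal F(W)$, including $c$, and $j_c$ other constraints of $\mathcal F$. Then $i_c+j_c\le D$. Conditional Cauchy–Schwarz gives $\|f_c\|_2^2\le p\|G^c\|_2^2\le pu_\ell^2j_c$. Summands with disjoint scopes are independent, so
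$$\operatorname{Var}G_{\ell+1}\le\sum_ci_c\|f_c\|_2^2\le|\mathcal F(W)|\,\frac{pD^2}4\,u_\ell^2 .$$
Also $\mathbb EG_{\ell+1}\le|\mathcal F(W)|\bar p\Lambda^\ell$. Hence $u_{\ell+1}\le\alpha u_\ell+\sqrt D\,\bar p\Lambda^\ell$. This gives $u_L\le2\alpha^L\sqrt{\bar p}$, which implies (1).

*Theorem 2.* Take $\alpha=\max\{1,e-\eta\}$. Put $j=|S_c\cap W|\ge1$ and $r=k-j$. The forbidden patterns of $c$ differ pairwise in every coordinate. Therefore $\|f_c\|_\infty\le q^{-r}\|G^c\|_\infty$, and $f_c$ is supported on an event of probability at most $q^{1-j}$.

Let $z_\ell$ be the maximum of $q^{-j/2}\|f_c\|_\infty$ over all summands of all the functions $G_{\ell+1}$. Then $\|G_{\ell+1}\|_2\le D\sqrt q\,z_\ell$. For $\ell=0$ we have $\|f_c\|_\infty\le\min\{q^{-r},\Lambda/D\}$, so $z_0\le q^{-k/2}\sqrt{\Lambda/D}$.

For $\ell\ge1$, the overlaps $j'\le r$ of the summands of $G^c$ add up to at most $rd$. The sequence $q^{j'/2}/j'$ is increasing for $j'\ge3$. So the summands with $j'\ge3$ contribute at most $dq^{r/2}z_{\ell-1}$ to $\|G^c\|_\infty$. The others contribute at most $Dq^{2-k}\Lambda^{\ell}$. Thus, for $\ell\le L$,
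$$z_\ell\le\alpha z_{\ell-1}+q^{-k/2}D^{-1+o(1)} .$$
It follows that $z_{L-1}\le2\alpha^Lq^{-k/2}\sqrt{\Lambda/D}$. Since $Dq^{(1-k)/2}\le\sqrt\Lambda$, we obtain (1). ∎

From now on we assume (H).

## 3. The linear program and the algorithms

Fix a constraint $c_*$ and an integer $M\ge D^2$. A *cluster* is a set $\mathcal A\ni c_*$ of at most $M$ constraints that is connected in the dependency graph. There are $e^{O(M\log D)}$ clusters. Let $S(\mathcal A)$ be the union of the scopes in $\mathcal A$. A *family* $y$ assigns to each cluster a real function $y_{\mathcal A}$ of $X_{S(\mathcal A)}$. We write $y_*$ for $y_{\{c_*\}}$.

A *state* is a triple $J=(\mathcal A,\mathcal T,\xi)$, where $\mathcal A$ is a cluster and $\mathcal T\subseteq\mathcal A$. The constraints of $J$ are the *fresh* ones, $\mathcal F=\mathcal C\setminus\mathcal A$, and the *worn* ones, $\mathcal T$. The partial assignment $\xi$ *pins* some variables of $S(\mathcal A)$ that lie in no fresh constraint. All other variables are *free*.

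The *mass* of $c$ is $\beta_c=\mathbb E[B_c\mid\xi]$. For a function $\phi$ of $X_{S(\mathcal A)}$, put
$$Z(J;\phi)=\mathbb E\Big[\phi\,y_{\mathcal A}\prod_{c\in\mathcal T}(1-B_c)\,\Big|\,\xi\Big],\qquad Z(J)=Z(J;1).$$

We use three operations on states.

- *Wearing* a fresh constraint adds it to both $\mathcal A$ and $\mathcal T$.
- *Deleting* $c$, written $J-c$, puts $c$ in $\mathcal A\setminus\mathcal T$.
- *Pinning* free variables of $S(\mathcal A)$ first wears the fresh constraints containing them, and then extends $\xi$.

A family is *feasible* if it satisfies the following linear conditions.

- **(L1)** $y_{\mathcal A}=\mathbb E[(1-B_c)y_{\mathcal A\cup\{c\}}\mid X_{S(\mathcal A)}]$ whenever $c\notin\mathcal A$ and both sets are clusters.
- **(L2)** $y_{\mathcal A}$ equals its average over $X_v$ whenever $v$ lies in no constraint outside $\mathcal A$.
- **(L3)** $y\ge0$ and $\mathbb Ey_*=1$. Moreover, $Z(J)\ge(1-2\beta_c)Z(J-c)$ whenever $J$ and $J-c$ are states and, at each free variable, the constraints of $J$ have total mass at most $1/(4k)$.

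By (L1), wearing preserves $Z(J;\phi)$, and pinning to random values preserves it in expectation. By (L2), $Z(J;\phi)=Z(J)\,\mathbb E[\phi\mid\xi]$ if no constraint of $J$ meets the free variables of $\phi$.

The true family
$$y^{\rm true}_{\mathcal A}=\mathbb E\Big[\prod_{c\notin\mathcal A}(1-B_c)\,\Big|\,X_{S(\mathcal A)}\Big]\Big/\,\mathbb E\prod_{c\ne c_*}(1-B_c)$$
is feasible. Only the last part of (L3) needs comment. The local lemma [4] says that if $\beta_c\le t_c\prod_{b\sim c}(1-t_b)$ for all $c$, with $t_c\in[0,1)$, then $c$ is violated with probability at most $t_c$ given that any set of other constraints holds. Apply it on the free variables with $t_c=2\beta_c$. A constraint without free variables is either irrelevant or makes the inequality trivial.

**Theorem 4 (stability).** Let $y$ be feasible. Let $\tilde y$ be a family with $|\tilde y|\le y$ that satisfies (L1) and (L2) up to pointwise error $e^{-3M}$. Then
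$$\big|\mathbb E[B_{c_*}\tilde y_*]-\mathbb E[B_{c_*}y_*]\,\mathbb E\tilde y_*\big|\le\lambda_0:=D^{10}e^{-M/(2D^2)} .$$

We prove this in Section 4. First we deduce Theorems 1 and 2. Since $m\le nD$, we can choose $M=O(D^2\log(nD/\varepsilon))$ with $\lambda_0\le\varepsilon/(16m)$. Then $e^{O(kM\log(qD))}$ is within the claimed running time.

Let $\mu^-$ and $\mu$ be uniform on the solutions of $\mathcal C\setminus\{c_*\}$ and of $\mathcal C$, respectively. The local lemma gives $\mu^-(B_{c_*})\le2p\le1/2$.

### Counting

The program has rational coefficients and size $e^{O(kM\log(qD))}$. Find any feasible point $y'$. Apply Theorem 4 to
$$y=(y'+y^{\rm true})/2,\qquad \tilde y=(y'-y^{\rm true})/2 .$$
Since $\mathbb E\tilde y_*=0$, the number $\mathbb E[B_{c_*}y'_*]$ is within $2\lambda_0$ of $\mu^-(B_{c_*})$.

Do this for each instance $\{c_1,\dots,c_i\}$, with $c_*=c_i$. The product of the $m$ numbers $1-\mu^-(B_{c_i})$ is the fraction of assignments that are solutions. We obtain it within a factor $1\pm\varepsilon$.

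### Sampling

We convert a sample of $\mu^-$ into an approximate sample of $\mu$. The use of a Dirichlet form for this purpose follows [8].

Let $\Omega$ be the set of pairs $(\mathcal A,x)$, where $\mathcal A$ is a cluster and $x$ is a full assignment satisfying every constraint outside $\mathcal A$. Let $\Omega^-$ consist of the pairs with $\mathcal A=\{c_*\}$, and let $\Omega^+\subseteq\Omega^-$ consist of those that satisfy $c_*$. Regard $\mu^-$ and $\mu$ as uniform on these two sets. The local lemma gives an explicit bound $|\Omega|/|\Omega^+|\le N=e^{O(M\log D)}$.

Define a chain $P$ on $\Omega$. With probability $1/2$ it stays put. Otherwise it tries a uniformly chosen one of the following $m+n$ moves:

- toggle the membership of a given constraint in $\mathcal A$, if the result lies in $\Omega$;
- resample a given variable, if it lies in no constraint outside $\mathcal A$.

The matrix $P$ is symmetric with spectrum in $[0,1]$. So if $|g|\le1$ and $f=P^tg$, then
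$$\sum_{u,u'}P(u,u')(f(u)-f(u'))^2\le|\Omega|/t .$$

Define $\tilde y$ by inserting the factor $f(\mathcal A,X)$ into the conditional expectation that defines $y^{\rm true}$. Then $|\tilde y|\le y^{\rm true}$. The pointwise errors of $\tilde y$ in (L1) and (L2) are at most
$$\frac{2(m+n)q^{kM}}{|\Omega^-|}\sum_{u,u'}P(u,u')|f(u)-f(u')|\le\frac{2(m+n)q^{kM}N}{\sqrt t}.$$
Choose $t$ to make this at most $e^{-3M}$. Theorem 4 gives $|\operatorname{Cov}_{\mu^-}(B_{c_*},f)|\le\lambda_0$, and hence $|\mu(f)-\mu^-(f)|\le2\lambda_0$. As $g$ was arbitrary, $\mu^-P^t$ and $\mu P^t$ are within $\lambda_0$ in total variation.

The algorithm runs $t$ steps from its input and reaches some $u$. It then makes independent $t$-step runs from $u$ until one ends in $\Omega^+$, and outputs that endpoint.

If $u\sim\mu P^t$, then $u$ has probability $P^t(u,\Omega^+)/|\Omega^+|$. In that case the output is exactly uniform on $\Omega^+$, and the expected number of runs is at most $N$. Abort after $\lceil N/\lambda_0\rceil$ runs. The conversion then has error at most $2\lambda_0$.

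Starting from a uniform assignment and inserting the $m$ constraints in turn proves the sampling claims.

## 4. Proof of Theorem 4

### 4.1 Regular states and the potential

Fix $\kappa\in(0,1/10)$ so small that
$$\vartheta\alpha<1,\qquad\text{where }\ \vartheta=\frac{e^{9\kappa}}{(1-4\kappa)e}.$$
Put $a=D^{1/25}$ and $\gamma=a^4/D$. Thus $k\le a^{1/4}$.

Constants $C$ depend only on $\alpha$, and $A\lesssim A'$ means $A\le C\Lambda^CA'$. All $o(1)$ terms are uniform as $D\to\infty$. When a state is fixed, expectations are over its free variables.

A state is *inner* if $|\mathcal A|<M/2$, and *outer* otherwise. Every construction below adds only $O(a^4D)<M/2$ constraints to the cluster of an inner state, and keeps the cluster connected. So all the states we write down exist.

For each constraint of a state, fresh or worn, put
$$x_c=\min\{1,aD(\beta_c+\bar p)\},\qquad w_c=\log(1+x_c)\in[x_c/2,x_c].$$
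Let $w(v)$ be the sum of $w_c$ over the constraints of the state that contain $v$. Always $w_c\ge aD\bar p/2$, and fresh constraints have $w_c\le2aD\bar p$.

A worn constraint is *solid* if $x_c=1$, and *dust* otherwise. A variable is *live* if it lies in a fresh constraint. A state is *regular* if
$$w(v)\le a^3\ \text{ for free }v,\qquad \beta_c\le\gamma\ \text{ for all its constraints},\qquad w(v)\le a^2\ \text{ for live }v .$$
It is *clean* if it is regular and has no dust. Both properties survive deletions. The root state $J_*=(\{c_*\},\emptyset,\emptyset)$ is clean.

In a regular state $\beta_c\le2\gamma w_c$, so the total mass at a free variable is at most $2a^7/D$. Thus (L3) applies, and for any set $\mathcal N$ of its constraints,
$$1\le\frac{Z(J-\mathcal N)}{Z(J)}\le\exp\Big(3\sum_{c\in\mathcal N}\beta_c\Big). \tag{2}$$
The constraints that meet a set of at most $2a^4$ free variables have total mass at most $4a^{11}/D$. Deleting them shows that, for $\phi\ge0$ depending on such a set,
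$$Z(J;\phi)\le(1+o(1))\,Z(J)\,\mathbb E\phi. \tag{3}$$

By (L2) and deletions from $J_*$, a state with no worn constraint has $1\le Z\le e^{3\bar p|\mathcal A|}$. Hence every state has $Z\le e^{3\bar p|\mathcal A|}$, and every regular state has $Z\ge e^{-M}$.

Let $\theta_c\in[0,1]$ be the number of free variables of $c$ plus the number of its live variables, all divided by $2k$. For a number $\lambda\ge\lambda_0$ chosen below, define
$$\Phi(J)=a\bar p|\mathcal A|+\frac1D\sum_{c\in\mathcal T}\theta_cw_c,\qquad \Psi(J)=\lambda Z(J)^{-2\kappa}e^{\kappa\Phi(J)},\qquad V(J)=Z(J)\Psi(J).$$
Set $V(J)=0$ if $Z(J)=0$.

Deleting a worn constraint does not increase $\Psi$. Deleting a fresh one multiplies $\Psi$ by at most $e^{a\bar p}$. The upper bound on $Z$ gives $\Psi\ge\lambda_0e^{|\mathcal A|/D^2}$. Consequently
$$\Psi\ge D^{10}\ \text{ on outer states},\qquad V\ge e^{-2M}\ \text{ on regular states}. \tag{4}$$

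### 4.2 The bootstrap

Define $\tilde Z$ from $\tilde y$ as $Z$ was defined from $y$. Put $h(J)=\tilde Z(J)/Z(J)\in[-1,1]$ when $Z(J)>0$.

Each identity for $Z$ below uses (L1) and (L2) at most $M^2$ times. It therefore holds for $\tilde Z$ up to an error $M^2e^{-3M}$. By (4), this is at most $D^{-20}V(J)$ for every regular $J$. We call such errors *negligible*.

A *test* in $J$ consists of:

- sets $W\subseteq U\subseteq S(\mathcal A)$ of free variables, where $W$ lies in a union of two scopes and $|U|\le a^4$;
- indicators $I\le B$, where $B$ is a function of $X_W$ and $I$ is a function of $X_U$.

Put
$$T(J,I)=\frac{|\tilde Z(J;I)-h(J)Z(J;I)|}{V(J)} .$$
This is proportional to $1/\lambda$, and there are finitely many tests. Let $\lambda\ge\lambda_0$ be the least number for which all tests satisfy
$$T(J,I)\le\mathbb EB+D^{-3}\quad\text{for clean }J, \tag{A1}$$
$$T(J,I)\le a^{1/3}(\mathbb EB+D^{-3})\quad\text{for regular }J. \tag{A2}$$

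We will prove both inequalities with an extra factor $1/2$. Minimality then forces $\lambda=\lambda_0$. Theorem 4 follows from (A1) for $J_*$ and $I=B=B_{c_*}$, since $V(J_*)\le 2\lambda_0$.

For outer states, (4) already gives $T\le2/\Psi\le2D^{-10}$. It remains to treat inner states.

### 4.3 Deleting constraints

Let $c$ be a constraint of a regular state $J$. We have $Z(J)=Z(J-c)-Z(J-c;B_c)$, and likewise for $\tilde Z$. Together with (L3), this gives
$$|h(J)-h(J-c)|\le(1-2\gamma)^{-1}\,T(J-c,B_c)\,\Psi(J-c). \tag{5}$$
This holds as written for worn $c$, and up to a negligible error for fresh $c$.

**Lemma 5.** Let $J$ be regular. Let $J^\circ$ be obtained by deleting its dust, and let $\delta$ be the total mass of that dust. Then
$$|h(J)-h(J^\circ)|\le a^{-1/3}\Psi(J),\qquad \Psi(J^\circ)\le e^{-3\delta}\Psi(J).$$

*Proof.* Add the dust back one constraint at a time. Dust without free variables has no effect. Any other dust constraint $c$ multiplies the current $\Psi$ by at least $\exp(\kappa a(\beta_c+\bar p)/(4k))$. This proves the second claim.

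By (5) and (A2), adding $c$ changes $h$ by at most $2a^{1/3}(\beta_c+\bar p)$ times the current $\Psi$. So the change in $h$ is at most $8k/(\kappa a^{2/3})\le a^{-1/3}$ times the increase in $\Psi$. Summing proves the first claim. ∎

A *node* is a pair $(J,c)$ with $J$ clean, $c\in\mathcal A\setminus\mathcal T$ and $1/(2aD)\le\beta_c\le\gamma$. If $c$ is solid in a clean state $J$, then $(J-c,c)$ is a node.

The test of a node has $I=B=B_c$, with $W$ the set of free variables of $c$. Its set $U$ consists of $W$ and the free variables of all solid constraints meeting $W$. Thus $|U|\le k+2k^2a^3\le a^4/2$. Write
$$T(J,c)=T(J,B_c),\qquad R(J,c)=Z(J;B_c)/Z(J).$$

For any test, let $J_0$ be the random state obtained by pinning $U$ to $X_U$. Put
$$\pi^+=\Pr[I=1,\ Z(J_0)>0]\le\mathbb EB .$$

**Lemma 6.** Every node has $T\le5\Lambda/D$. Every inner node has $\pi^+\le R+5\Lambda/D$.

*Proof.* We may assume that $J$ is inner. Let $\mathcal E$ be the set of solid constraints meeting $W$, and let $b_1,\dots,b_s$ be the other constraints of $J$ meeting $U$. Put
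$$I_0=B_c\prod_{b\in\mathcal E}(1-B_b),\qquad I_i=I_0B_{b_i}\quad(i\ge1).$$
Let $J^{(i)}=J-\mathcal E-\{b_j:j\ge i\}$. No constraint of $J^{(0)}$ meets $U$. Splitting according to the first violated $b_i$ gives
$$Z(J;B_c)=Z(J^{(0)})\,\mathbb EI_0-\sum_{i\ge1}Z(J^{(i)};I_i). \tag{6}$$
The same holds for $\tilde Z$ up to a negligible error.

At most $D$ of the $b_i$ meet $W$, and these are fresh. The other $B_{b_i}$ are independent of $B_c$. Since $s\le a^4D$,
$$\sum_{i\ge1}\big(\mathbb E[B_cB_{b_i}]+D^{-3}\big)\le\frac\Lambda D+\frac{4\gamma a^{11}}D+\frac{a^4}{D^2}\le\frac{2\Lambda}D .$$
By (2), (3) and (6), $R\ge\mathbb EI_0-4\Lambda/D$. As $\pi^+\le\mathbb EI_0$, the second claim follows.

For the first claim, subtract $h(J)$ times (6) from its version for $\tilde Z$. In the $i$th term, replace $h(J)$ by $h(J^{(i)})$. By (5) and (A1),
$$|h(J^{(i)})-h(J)|\lesssim a^{11}D^{-1}\Psi(J).$$
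The terms on the right of (6) have total size $O(\gamma)Z(J)$. So the replacements cost $o(1/D)\,V(J)$.

After the replacement, the term $i=0$ vanishes. For $i\ge1$, apply (A1) to the test $I_i\le B_cB_{b_i}$ and use $V(J^{(i)})\le2V(J)$. These terms total at most $(4\Lambda/D)V(J)$. ∎

Now use (5) with Lemma 6 for solid constraints, and with (A1) for fresh ones. For every constraint $c$ of a clean state $J$, this gives
$$|h(J)-h(J-c)|\lesssim\frac{w_c}D\,\Psi(J-c). \tag{7}$$

### 4.4 Restoring regularity

Fix an inner regular state $J$ and a test. Starting from $J_0$, construct states $J_t$ as follows. Stop if $Z(J_t)=0$, or $J_t$ is outer, or $J_t$ is regular. Otherwise use the first rule that applies, breaking ties in a fixed order.

1. If a free variable $v$ has $w(v)>a^3$, pin it to $X_v$. Set $g_t=a^3/(4kD)$.
2. If a constraint has mass greater than $\gamma$, pin all its free variables to their values in $X$. Set $g_t=\gamma/2$.
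3. If a live variable $v$ has $w(v)>a^2$, wear all fresh constraints containing it. Set $g_t=a^2/(4kD)$.

Fresh constraints contribute at most $2a\Lambda<a^2$ to $w(v)$, and have mass below $\gamma$. So the variables chosen lie in $S(\mathcal A)$, and the steps are legal. Each step pins a variable or wears a constraint. The process therefore stops at a bounded time $\tau$. Put $K=J_\tau$, and let $\mathbb E_t$ denote expectation given the values pinned in $J_t$.

A step *affects* the constraints that it wears or in which it pins a variable. There are at most $D$ of them. Let $\mathcal M_t$ be the set of constraints affected in passing from $J$ to $J_t$. Define
$$Y_t=\frac1D\sum_{c\in\mathcal M_t:\ S_c\cap W=\emptyset}w_c(J_t),\qquad d_t=\frac1D\sum_{c\in\mathcal M_{t+1}\setminus\mathcal M_t}w_c(J).$$
Both $d_t$ and $g_t$ are determined at time $t$. Since $a\bar p\le2w_c/D$, and at most $2D$ constraints meet $W$,
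$$\Phi(J_t)\le\Phi(J)+3Y_t+2. \tag{8}$$

We claim that
$$d_t\le\zeta g_t,\qquad\text{where }\zeta=a^{-1/2}\text{ if $J$ is clean, and }\zeta=4k\text{ otherwise}. \tag{9}$$
Rules 2 and 3 have $d_t\le ka^3/D$ and $d_t\le2a\Lambda/D$, respectively, which suffices. Rule 1 has $d_t\le a^3/D$, which suffices for $\zeta=4k$.

If $J$ is clean, the variable in rule 1 was live in $J$. Otherwise all its constraints were solid, and its weight could not have increased. So in this case $d_t\le a^2/D$, and (9) follows.

**Lemma 7.** For $t<\tau$,
$$\mathbb E_tZ(J_{t+1})=Z(J_t),\qquad \mathbb E_te^{Y_{t+1}}\le e^{Y_t+d_t},\qquad \mathbb E_t\big[1_{Z(J_{t+1})>0}\,e^{\Phi(J_{t+1})}\big]\le e^{\Phi(J_t)-g_t}.$$

*Proof.* The first statement follows from (L1). Use primes for quantities after the step. Masses are martingales, and $e^{w_c}=1+x_c$ is concave in the mass. So for numbers $s_c\in[0,1]$ determined at time $t$, Hölder's inequality over the at most $D$ affected constraints gives
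$$\mathbb E_t\exp\Big(\frac1D\sum_{c\text{ affected}}s_c(w'_c-w_c)\Big)\le1. \tag{10}$$
This proves the second statement.

The numbers $\theta'_c$ are determined at time $t$, and $\theta'_c\le\theta_c$. Wearing constraints adds at most $3a\Lambda/D$ to $\Phi$. In rules 1 and 3, every $\theta_c$ with $v\in S_c$ drops by at least $1/(2k)$. So (10) with $s_c=\theta'_c$ gives
$$\mathbb E_te^{\Phi'-\Phi}\le\exp\Big(\frac{3a\Lambda}D-\frac{w(v)}{2kD}\Big)\le e^{-g_t}.$$

In rule 2 we have $\Phi'-\Phi\le Q$, where $Q=\sum_{c\text{ affected}}(w'_c/D+a\bar p)\ge0$. Since rule 1 did not apply, (10) gives
$$\mathbb E_te^Q\le e^{(ka^3+a\Lambda)/D}\le1+\gamma/2 .$$
With probability greater than $\gamma$ the chosen constraint is violated, and then $Z(J_{t+1})=0$. As $e^Q\ge1$, we get $\mathbb E_t[1_{Z(J_{t+1})>0}\,e^Q]\le1-\gamma/2\le e^{-g_t}$. ∎

The argument for the second statement also applies when we pin $U\setminus W$ one variable at a time. Together with (3) and (8), it gives
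$$\mathbb E[e^{Y_0}\mid X_W]\le e^{a^7/D},\qquad Z(J_0)\le2Z(J),\qquad V(J_0)\le Ce^{3\kappa Y_0}V(J). \tag{11}$$

**Lemma 8.** We have $\mathbb E_0V(K)\le V(J_0)$ and $\mathbb E_0\sum_{t<\tau}d_tV(J_t)\le C\zeta V(J_0)$. Moreover,
$$\mathbb E_0[Y_\tau V(K)]\le CV(J_0)\cdot\begin{cases}(e^{Y_0}-1+\zeta)^\kappa&\text{if $J$ is clean},\\ ke^{\kappa Y_0}&\text{otherwise}.\end{cases}$$

*Proof.* Lemma 7 and Hölder's inequality give $\mathbb E_tV(J_{t+1})\le e^{-\kappa g_t}V(J_t)$. The first two claims follow by telescoping and (9).

Put $\Gamma_t=\sum_{s<t}g_s$, and suppose that $J$ is clean. The three processes
$$Z(J_t),\qquad 1_{Z(J_t)>0}\,e^{\Phi(J_t)+\Gamma_t},\qquad e^{-\Gamma_t}(e^{Y_t}-1+\zeta)$$
are nonnegative supermartingales. For the third, use Lemma 7, (9) and the inequality $(1-\zeta)(1-e^{-g})\le1-e^{-(1-\zeta)g}$.

Now $Y_\tau\le C(e^{Y_\tau}-1)^\kappa$. Apply Hölder's inequality to the three processes at time $\tau$, with weights $1-2\kappa,\kappa,\kappa$. This proves the clean case.

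In the other case, Jensen's inequality lets us repeat the argument with $Y_t/(4k)$ in place of $Y_t$ and $1$ in place of $\zeta$. ∎

### 4.5 The recursion

Suppose that $Z(K)>0$, that $K$ is inner, and that $Y_\tau\le1/3$. Then $K$ is regular. List as $c_1,\dots,c_s$ the constraints that are fresh in $J$, meet $W$, and are solid in $K$. The *children* of the test are the inner nodes $(K_i,c_i)$, where
$$K_i=K^\circ-\{c_i,\dots,c_s\}.$$
In all other outcomes there are no children.

Let $\mathcal N$ be the set of constraints of $J$ that meet $U$. Define the random variables
$$\sigma=\sum_iR(K_i,c_i),\qquad \rho=\frac{Z(K-\mathcal N)}{Z(J)},\qquad F=\min\Big\{\frac{Z(K)}{Z(J)},\ \rho e^{-\sigma}\Big\}.$$

**Lemma 9.** We have
$$T(J,I)\le e^{4\kappa}\,\mathbb E\Big[IF^{1-2\kappa}\sum_iT(K_i,c_i)\Big]+\mathrm{Err}+D^{-20}.$$
Here $\mathrm{Err}\lesssim a^{-\kappa/2}\pi^++a^8D^{-1}\mathbb EB$ if $J$ is clean, and $\mathrm{Err}\lesssim k\,\mathbb EB$ otherwise.

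*Proof.* By (L1), $Z(J;I)=\mathbb E[IZ(K)]$, and likewise for $\tilde Z$. Hence
$$T(J,I)V(J)\le\mathbb E\big[IZ(K)\,|h(K)-h(J)|\big]+D^{-20}V(J).$$
Outcomes with $Z(K)=0$ contribute nothing. If $K$ is outer, then $|h(K)-h(J)|\le2D^{-10}\Psi(K)$ by (4).

In the remaining outcomes $K$ is regular. Put $N_t=J^\circ-\mathcal M_t$. This clean state is obtained from $J_t$ by deleting worn constraints and then forgetting pins that meet no remaining constraint. So $\Psi(N_t)\le\Psi(J_t)$. We bound the change in $h$ along the chain
$$J,\ J^\circ,\ N_0,\ \dots,\ N_\tau,\ K^\circ,\ K .$$

- The first and last links cost at most $a^{-1/3}(\Psi(J)+\Psi(K))$, by Lemma 5.
- The link from $J^\circ$ to $N_0$ costs $\lesssim a^7D^{-1}\Psi(J)$, by (7).
- The link from $N_t$ to $N_{t+1}$ costs $\lesssim d_t\Psi(J_t)$, by (7).
- To pass from $K^\circ$ to $N_\tau$, delete the solid members of $\mathcal M_\tau$ and then forget the new pins, which has negligible cost. Delete $c_s,\dots,c_1$ first. By (5), these deletions cost at most $e^\kappa\Psi(K^\circ)\sum_iT(K_i,c_i)$. By (7), each other deletion costs $\lesssim\Psi(K)/D$.

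We count these other deletions. At most $2DY_\tau$ of them avoid $W$, and at most $2D$ meet $W$. If $J$ is clean and $Y_\tau\le1/3$, those meeting $W$ were solid in $J$, so they number at most $4ka^3$. Their total cost is therefore $\lesssim(Y_\tau+a^{-1/3})\Psi(K)$ if $J$ is clean, and $\lesssim(Y_\tau+1)\Psi(K)$ otherwise.

Multiply all costs except those of the children by $Z(K)/V(J)$, and apply $\mathbb E_0$. Use $\mathbb E_tZ(K)=Z(J_t)$, Lemma 8 and (11). If $J$ is clean, the result is
$$\lesssim 1_{Z(J_0)>0}\,e^{3\kappa Y_0}(e^{Y_0}-1+\zeta)^\kappa\ \lesssim\ \zeta^\kappa1_{Z(J_0)>0}+\frac{e^{Y_0}-1}\zeta .$$
For the last step, split according to whether $e^{Y_0}-1\le\zeta$. If $J$ is not clean, the result is $\lesssim ke^{Y_0}$. Multiplying by $I\le B$ and averaging with (11) gives the stated bounds on $\mathrm{Err}$.

It remains to bound the coefficient of the children. Let $\delta$ be the dust mass of $K$. Lemma 5, (8) and $Y_\tau\le1/3$ give
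$$\frac{Z(K)\Psi(K^\circ)}{V(J)}\le e^{3\kappa}\Big(\frac{e^{-3\delta}Z(K)}{Z(J)}\Big)^{1-2\kappa}.$$
Also, by (2),
$$Z(K)\le Z(K^\circ)=Z(K_1)\prod_i\big(1-R(K_i,c_i)\big)\le e^{-\sigma}Z(K^\circ-\mathcal N)\le e^{3\delta-\sigma}Z(K-\mathcal N).$$
Hence $e^{-3\delta}Z(K)/Z(J)\le F$, as required. ∎

The factor $\rho$ can be large, but it is harmless on average.

**Lemma 10.** We have $\mathbb E_0\rho\le1+o(1)$. If $b$ is fresh in $J$ and meets $W$, and $\phi\ge0$ is a function of $X_{S_b}$, then
$$\mathbb E_0[\rho\,\mathbb E_\tau\phi]\le(1+o(1))\,\mathbb E_0\phi .$$

*Proof.* Let $\mathcal N'$ be the set of constraints of $J$ meeting $U\cup S_b$. By positivity and (L2),
$$Z(K-\mathcal N)\,\mathbb E_\tau\phi\le Z(K-\mathcal N';\phi).$$
By (L1), the process $Z(J_t-\mathcal N';\phi)$ is a martingale. By (L2), its initial value is $Z(J-\mathcal N')\,\mathbb E_0\phi$. Now apply (2). For the first claim, take $\phi=1$ and $\mathcal N'=\mathcal N$. ∎

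### 4.6 Contraction

For a nonnegative function $f$ on inner nodes, define
$$\mathcal Kf(J,c)=e^{4\kappa}\,\mathbb E\Big[B_cF^{1-2\kappa}\sum_if(K_i,c_i)\Big].$$
Put $r=R+1/D$.

A test has at most $2D$ children. We have $F^{1-2\kappa}(\sigma+2)\le C(1+\rho)$, and $F=0$ when $Z(J_0)=0$. So Lemma 10 gives, for every test in an inner regular state,
$$\mathbb E\Big[IF^{1-2\kappa}\sum_ir(K_i,c_i)\Big]\le C\pi^+. \tag{12}$$

On inner nodes, $\pi^+\lesssim r$ by Lemma 6. Hence $\mathcal Kr\lesssim r$. Since $a^8\gamma/D\le a^{-1}/D$, Lemma 9 gives $T\le\mathcal KT+C\Lambda^Ca^{-\kappa/2}r$. Iterating, and using $\Lambda^{O(L)}=D^{o(1)}$, we obtain
$$T\le\mathcal K^{L+2}T+o(1)\,r. \tag{13}$$

**Lemma 11.** For every inner node $(J,c)$ with fresh set $\mathcal F$, and every $\ell\ge0$,
$$\big(\mathcal K^{\ell+1}T(J,c)\big)^2\le100\Lambda^2\,\vartheta^\ell\,R(J,c)\,\mathbb E[B_cG_\ell(\mathcal F,W)].$$

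*Proof.* Put $\bar\rho=(1-4\kappa)\rho+4\kappa\ge\rho^{1-4\kappa}$. Lemma 10 also holds for $\bar\rho$. Since $\mathbb E[B_cF]\le R(J,c)$ and $F\le\rho e^{-\sigma}$, Cauchy–Schwarz gives
$$(\mathcal Kf)^2\le e^{8\kappa}R\ \mathbb E\Big[B_c\,\bar\rho\,e^{-(1-4\kappa)\sigma}\Big(\sum_if(K_i,c_i)\Big)^2\Big]. \tag{14}$$

A node has at most $D$ children. By (A1) and Lemma 6,
$$\sum_iT(K_i,c_i)\le5\Lambda\min\Big\{1,\sum_{b\in\mathcal F(W)}\mathbb E_\tau B_b\Big\}.$$
By Lemma 10, the expectation of $\bar\rho$ times this minimum, given $X_W$, is at most $(1+o(1))G_0(\mathcal F,W)$. With (14), this proves the case $\ell=0$.

For the induction step, put
$$H_\ell=\sum_{b\in\mathcal F(W)}B_b\,G_\ell(\mathcal F\setminus\mathcal F(U),S_b\setminus U).$$
The fresh constraints of a child lie in $\mathcal F\setminus\mathcal F(U)$ and contain no pinned variable. So the induction hypothesis, monotonicity and Cauchy–Schwarz give
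$$\Big(\sum_i\mathcal K^{\ell+1}T(K_i,c_i)\Big)^2\le100\Lambda^2\vartheta^\ell\,\sigma\,\mathbb E_\tau H_\ell. \tag{15}$$
Insert this in (14), and use
$$\sigma e^{-(1-4\kappa)\sigma}\le\frac1{(1-4\kappa)e}.$$
Finally, Lemma 10 and monotonicity give
$$\mathbb E[\bar\rho\,\mathbb E_\tau H_\ell\mid X_W]\le e^\kappa\,\mathbb E[H_\ell\mid X_W]\le e^\kappa\,G_{\ell+1}(\mathcal F,W).$$
The factors multiply to $\vartheta$, which completes the induction. ∎

We now bound $\mathcal K^{L+2}T$. Use (15) with $\ell=L$, together with $F^{1-2\kappa}\sqrt\sigma\le C(1+\rho)1_{Z(J_0)>0}$. Conditional Cauchy–Schwarz and Lemma 10, followed by Hölder's inequality, give
$$\mathcal K^{L+2}T\lesssim\vartheta^{L/2}\,\mathbb E\big[B_c1_{Z(J_0)>0}(\mathbb E_0H_L)^{1/2}\big]\le\vartheta^{L/2}(\pi^+)^{3/4}\,\|\mathbb E_0H_L\|_2^{1/2}.$$
Each function $G_L$ occurring in $H_L$ is independent of $X_U$. So conditional Cauchy–Schwarz and (1) give
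$$\|\mathbb E_0H_L\|_2\le D\sqrt{\bar p}\cdot2\Lambda\alpha^LD^{-1/2}\lesssim\alpha^LD^{-1/2}.$$
Since $\pi^+\lesssim r$ and $1/D\le r$, we conclude that
$$\mathcal K^{L+2}T\le C\Lambda^C(\vartheta\alpha)^{L/2}\,r=o(1)\,r .$$
The last step uses $\vartheta\alpha<1$ and $L/\log\Lambda\to\infty$. By (13), $T\le o(1)\,r$ on all inner nodes.

Insert this bound into Lemma 9, and use (12) and $\pi^+\le\mathbb EB$. For every test in an inner state $J$,
$$T(J,I)\le\begin{cases}o(1)\,\mathbb EB+D^{-20}&\text{if $J$ is clean},\\ C\Lambda^Ck\,\mathbb EB+D^{-20}&\text{if $J$ is regular}.\end{cases}$$
Since $k\le a^{1/4}$, both (A1) and (A2) hold with an extra factor $1/2$. This proves Theorem 4, and with it Theorems 1 and 2. ∎
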